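\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\pr}[1]{[\![#1]\!]}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\far}{\mathrm{far}}
\newcommand{\near}{\mathrm{near}}

\begin{document}
\title[Global dynamics of the planar Landau equation]{On the global dynamics of the inhomogeneous Landau equation with large planar data: hard, Maxwellian and moderately soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
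\maketitle

\begin{abstract}
We study the Landau equation, the grazing limit of the non-cutoff Boltzmann equation, for periodic flows depending on one space variable. The velocity is three-dimensional and the kernel $|v-v_*|^{\gamma+2}$ is not truncated. The initial datum is any non-negative function with finite entropy and finite moments. We prove the following.

(1). For $-2\le\gamma\le1$ there is a global renormalized solution which obeys the local conservation laws of mass, momentum and energy and propagates all moments.

(2). For $-2<\gamma\le1$ this solution is smooth, with uniform bounds, after a finite time controlled by the entropy and one moment of the datum.

(3). It converges in every weighted $C^k$ norm to the Maxwellian with the initial mass, momentum and energy. The rate is exponential if $\gamma\ge0$.

No a priori bound on the solution is assumed, although the problem is supercritical for $\gamma<1$. The main tools are an uncertainty principle on the collision spheres, which couples the entropy dissipation to Bony's interaction functional, and a De Giorgi iteration in $L^1$.

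\medskip
{\bf MSC2020:} 35Q20; 35B40, 35B65, 82C40.
\end{abstract}

\tableofcontents

\section{Introduction}

He and Jiang \cite{HJ} described the long-time behavior of large solutions of the non-cutoff Boltzmann equation on the torus. They assumed that, for all times, the density is bounded below and the solution is bounded in a weighted $H^{3/2+}_xL^2_v$ space. The question behind their theorem is whether the equation produces such bounds by itself. We show that, from a finite time on, it does so for planar flows in the grazing limit.

\subsection{Landau equation: basic assumptions and properties}
The unknown $f(t,x,v)\ge0$ depends on $t\ge0$, $x\in\TT=\R/\mathbb Z$ and $v\in\R^3$, and solves
\begin{equation}\label{L}
\cT f:=\pa_tf+v_1\pa_xf=Q(f,f),\qquad f|_{t=0}=f_0 .
\end{equation}
Let $z=v-v_*$ and let $\Pi$ be the orthogonal projection onto $z^\perp$. Set
\[
a(z)=\Phi(|z|)\Pi,\quad \Phi(r)=r^{\gamma+2},\quad A[g]=a*_vg,\quad b[g]=\na\cdot A[g],\quad c[g]=-\na\cdot b[g].
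\]
The symbols $\na$, $\na^2$, $\Delta$ act on $v$. The collision operator is
\[
Q(g,h)=\na\cdot\big(A[g]\na h-b[g]h\big)=A[g]:\na^2h+c[g]h,
\]
and $c[g]=2(\gamma+3)|\cdot|^\gamma*_v g$. We assume $-2\le\gamma\le1$. As usual $f_*=f(v_*)$. Since $\na\cdot a=-2\Phi z/|z|^2$, we have
\begin{equation}\label{weak}
\begin{gathered}
\int Q(f,f)\varphi\,dv=\frac12\iint ff_*\,K\varphi\,dvdv_*,\\
K\varphi=\Phi\Big(\Pi:(\na^2\varphi+\na^2\varphi_*)-\frac{4z}{|z|^2}\cdot(\na\varphi-\na\varphi_*)\Big).
\end{gathered}
\end{equation}
In particular $K\varphi=0$ for $\varphi=1,v,|v|^2$.

We normalize the datum by
\begin{equation}\label{norm}
\iint f_0\,(1,v,|v|^2)\,dvdx=(1,0,3),
\end{equation}
so that its associated Maxwellian is $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. Other periods and other conserved quantities reduce to this case by scaling and a Galilean transformation. This only puts a positive constant in front of $Q$, which plays no role. The relative entropy and the local entropy dissipation are
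\begin{gather*}
H(f|M)=\iint\Big(f\log\frac fM-f+M\Big)dvdx,\\
D(f)(t,x)=\frac12\iint ff_*\Phi\,\big|\Pi(\na\log f-\na_*\log f_*)\big|^2dvdv_*.
\end{gather*}

We use the renormalized solutions of Villani \cite{Vi}.

\begin{defi}\label{def}
Let $f\ge0$ be weakly continuous in time with values in $L^1(\TT\times\R^3)$. Suppose that its mass is constant, that its entropy and fourth moment are locally bounded in time, and that $\sqrt{f(t,x,\cdot)}\in H^1_{loc}$ for almost every $(t,x)$. We call $f$ a renormalized solution if $f(0)=f_0$ and, for every $\beta(y)=y/(1+\delta y)$ with $\delta>0$,
\begin{equation}\label{ren}
\cT\beta(f)\ge Q(f,\beta(f))+c[f]\big(f\beta'(f)-\beta(f)\big)-\beta''(f)A[f]\na f\cdot\na f
\end{equation}
in distributions, the last term being locally integrable.
\end{defi}

\subsection{Short review of the problem}

\subsubsection{Linearized theory}
Global smooth solutions near a Maxwellian were constructed by Guo \cite{Guo}. Carrapatoso, Tristani and Wu \cite{CTW} obtained exponential decay in larger spaces, with polynomial weights when $\gamma\ge0$.

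\subsubsection{Entropy method and conditional regularity}
Desvillettes and Villani \cite{DV} proved that uniformly smooth solutions of the Boltzmann equation, with a suitable lower bound, converge to equilibrium. The hypothesis was weakened in \cite{HJ}. Imbert and Silvestre \cite{IS} reduced it to pointwise bounds on the mass, energy and entropy densities. The corresponding regularity theory for the Landau equation is in \cite{GIMV,CSS,HS,Sn}. In three space dimensions such bounds can fail for very hard potentials, as the singular solutions of \cite{BCG,JSW} show.

\subsubsection{Existence results}
Global renormalized solutions exist for large data \cite{Li,Vi,AV}. This theory gives neither conservation of energy, nor higher moments, nor regularity at any time. Spatially homogeneous solutions do not blow up \cite{GS}. Before this was known, eventual regularity and partial regularity were proved for them in \cite{DHJ} and \cite{GGIV}. Golding and Henderson \cite{GH} obtained global smooth solutions of the inhomogeneous Landau--Fermi--Dirac equation, where the exclusion principle bounds $f$.

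\subsubsection{One space variable}
The interaction functional of Bony \cite{Bo} was adapted to the Boltzmann equation by Cercignani \cite{Ce}. It gave global strong solutions for truncated cutoff kernels \cite{BCP,Wy}. Zhu \cite{Zhu} recently removed the truncation for hard spheres, that is, for $\gamma=1$. He also pointed out a scaling obstruction when $\gamma<1$, and it applies equally to \eqref{L}. The map
\[
f\mapsto f(\delta^{3+\gamma}t,\delta^{2+\gamma}x,v/\delta)
\]
preserves solutions and multiplies the mass of a localized cluster by $\delta^{1-\gamma}$. Hence a cold cluster can be strongly collisional and still have negligible mass, energy and entropy. We know of no unconditional result on regularity, or on convergence to the associated Maxwellian, for large inhomogeneous solutions of \eqref{L} in this range.

\subsection{Difficulties, new ideas and strategies}

\subsubsection{New ideas and strategies (I): propagation of moments}
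A collision between a fast and a slow particle lowers the high moments. A collision between two fast particles may raise them, and the number of such collisions is quadratic in the local density.

Bony's functional counts collisions with the weight $z_1^2$, so it misses pairs with $z_1\approx0$. Cercignani's remedy, also used in \cite{Zhu}, is to control those pairs by the entropy dissipation. We need a sharp form of this idea. Lemma \ref{unc} bounds the effect of collisions by the \emph{geometric mean} of the dissipation and Bony's quantity. For the fast particles, Bony's quantity is quadratic in their mass, so its square root is linear. The dissipation is integrable in time, and the estimate closes.

\subsubsection{New ideas and strategies (II): from integral to pointwise bounds}
We do not try to prevent cold clusters from forming. We show that they cannot last once the gas is near equilibrium in $L^1$.

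Consider the excess of $|f-M|$ over a given level. Its collisions with itself are not under control, but they conserve mass, momentum and energy. We therefore estimate the excess in $L^1$, and Bony's inequality takes the place of the averaging lemma. Where the excess is spread out in $v$, that inequality gives a quadratic gain. Where it is concentrated in $v$, the bulk of the gas is present and its diffusion gives a gain. De Giorgi's method was used near equilibrium in \cite{AMSY} and with the entropy in \cite{GGIV}. Our version requires no pointwise information on the density.

\subsubsection{New ideas and strategies (III): the mechanism for convergence}
The moments are bounded on average in time, and the total dissipation is finite. So there is a time interval with bounded moments and small dissipation. On it $f$ is close to $M$ in $L^1$, and hence pointwise. The entropy and a barrier at large velocities keep it close afterwards.

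\subsection{Notations and main results}
We write $\lr v=(1+|v|^2)^{1/2}$ and $B_R=\{|v|<R\}$, and we set
\begin{gather*}
\rho=\int f\,dv,\qquad m_N(t)=\iint f\lr v^Ndvdx,\\
E=(1+|v|^2+|v_*|^2)^{1/2},\qquad \pr w=\iint ff_*\,w\,dvdv_* .
\end{gather*}
Thus $\pr w$ is a function of $(t,x)$. The notation $X\lesssim Y$ means $X\le CY$. Finally, $\eta_*=\frac12\min_{|v|\le1}M$.

Throughout, $f_0\ge0$ satisfies \eqref{norm}, $H(f_0|M)\le H_0<\infty$, and $m_N(0)<\infty$ for every $N$.

\begin{thm}[Global existence]\label{T1}
Let $-2\le\gamma\le1$. Then \eqref{L} has a global renormalized solution $f$ with the following properties.
\begin{enumerate}
\item For $\psi=1,v,|v|^2$, we have $\pa_t\int\psi f\,dv+\pa_x\int v_1\psi f\,dv=0$ in distributions. Moreover \eqref{norm} holds at every time.
\item $H(f(t)|M)+\int_0^t\!\int D(f)\,dxd\tau\le H(f_0|M)$ for all $t\ge0$.
\item For all $N\ge4$ and $t\ge0$,
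\begin{equation}\label{mom}
m_N(t)+\int_0^tm_{N+\gamma-2}(\tau)\,d\tau\le C(N,\gamma,H_0)\big(m_N(0)+1+t\big).
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}[Global dynamics]\label{T2}
Let $-2<\gamma\le1$ and let $f$ be the solution constructed for Theorem \ref{T1}. There are $N_*=N_*(\gamma)$ and a finite time $T_*$, depending only on $\gamma$, $H_0$ and an upper bound for $m_{N_*}(0)$, such that the following hold.
\begin{enumerate}
\item {\bf (Regularity)} On $[T_*,\infty)\times\TT\times\R^3$, $f$ is a $C^\infty$ classical solution with $\rho\ge\frac12$. The function $\lr v^k\pa^\alpha f$ is bounded there, for every $k$ and every derivative $\pa^\alpha$ in $(t,x,v)$.
\item {\bf (Long time behavior)} For all $k$ and $\alpha$,
\[
\|\lr v^k\pa^\alpha(f-M)(t)\|_{L^\infty}\to0\quad\text{as }t\to\infty .
\]
If $\gamma\ge0$, the convergence is exponential.
\end{enumerate}
\end{thm}

\begin{rmk}
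The datum may be unbounded and may contain vacuum. For $t\ge T_*$, bounds of the kind assumed in \cite{HJ,DV,IS} are part of the conclusion. The time $T_*$ is not explicit, because Lemma \ref{relax} is proved by compactness.
\end{rmk}

\begin{rmk}
Theorem \ref{T2} is an analogue of Leray's eventual regularity theorem for the Navier--Stokes equations. We do not prove uniqueness, and we do not exclude singularities before $T_*$. The Coulomb case $\gamma=-3$ is not covered. Nor is the Boltzmann equation of \cite{HJ}: its dissipation controls only a fractional derivative on the sphere, which is too weak for our proof of \eqref{mom}.
\end{rmk}

\subsection{Organization of the paper}
Section 2 contains the estimates for the collision and transport operators. Section 3 introduces an approximate equation and bounds its moments. Theorem \ref{T1} is proved in Section 4. Section 5 passes from integral to pointwise bounds, and Section 6 proves Theorem \ref{T2}. The appendix states the results that we quote.

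\section{Analysis of the collision operator and the transport equation}

From now on we allow the regularized kernel $\Phi(r)=r^{\gamma+2}\chi_\eps(r)$, where $0<\eps<1$. Here $\chi_\eps\in C_c^\infty(0,\infty)$ takes values in $[0,1]$, equals $1$ on $[\eps,4/\eps]$, and satisfies $|\chi_\eps'|\lesssim1/r$. We keep the notations $Q,A,b,c,D,K$. The constants do not depend on $\eps$. Note that $|c[g]|\lesssim|\cdot|^\gamma*|g|$.

\subsection{An uncertainty principle on the sphere}

\begin{lem}\label{unc}
Let $F\ge0$ on $\Sp$ have mean $\bar F$, and let $I=\int|\na_\sigma F|^2/F\,d\sigma$.
\begin{enumerate}
\item If $\chi\in C^1(\Sp;[0,1])$ and $S=\int_{\operatorname{supp}\chi}F\sigma_1^2$, then
\[
\int\chi^2F\lesssim(1+\|\na_\sigma\chi\|_\infty^2)\big(S+\sqrt{SI}\big).
\]
\item If $S=\int_{\Sp}F\sigma_1^2$, then $\int|F-\bar F|\lesssim\sqrt{SI}$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $X=\sigma_1\na_\sigma\sigma_1$ satisfies $|X|\le|\sigma_1|$ and $\operatorname{div}X=1-3\sigma_1^2$. Integrating by parts,
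\[
\int\chi^2F\le3S+\sqrt{SI}+2\|\na_\sigma\chi\|_\infty\Big(S\int\chi^2F\Big)^{1/2},
\]
which gives (1).

For (2) take $\chi=1$. If $S\le I$, then $\int|F-\bar F|\le2\int F\lesssim\sqrt{SI}$. If $I\le S$, then $\int F\lesssim S$, and the Poincar\'e inequality gives
\[
\int|F-\bar F|\lesssim\int|\na_\sigma F|\le\Big(I\int F\Big)^{1/2}\lesssim\sqrt{SI}.\qedhere
\]
\end{proof}

\subsection{Upper bounds for the collision operator}
Fix $N\ge4$ and put $q=N+\gamma-2$, so that $0\le q\le N-1$. For a small $\vartheta=\vartheta(N)<\frac15$, define the overlapping sets of pairs
\[
\far=\{\min(\lr v,\lr{v_*})\le\vartheta E\},\qquad \near=\{\min(\lr v,\lr{v_*})\ge\vartheta E/2\},
\]
and the quantities
\[
\mathfrak f=\pr{E^{N+\gamma}\one_\far},\qquad
\mathfrak g=\pr{z_1^2E^q\one_\near}+D(f)^{1/2}\pr{z_1^2E^{N+q}\one_\near}^{1/2}.
\]

\begin{lem}\label{upper}
At each $(t,x)$ the following bounds hold.
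\begin{enumerate}
\item If $|\na^2\varphi|\le\lr v^{N-2}$, then $|\int Q(f,f)\varphi\,dv|\lesssim\mathfrak f+\mathfrak g$.
\item $\int Q(f,f)\lr v^Ndv\le-c\,\pr{E^{N+\gamma}\one_\far\one_{|z|\le4/\eps}}+C\mathfrak g$, with $c>0$.
\item If $|\na^2\varphi|\le1$, then $|\int Q(f,f)\varphi\,dv|\lesssim D(f)^{1/2}\pr{z_1^2E^3}^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the variables $Z=v+v_*$ and $z=r\sigma$, and let $F=ff_*$. The weight $E$ is constant on each sphere $\{Z,r\text{ fixed}\}$. Moreover
\[
K\varphi=4\Phi r^{-2}\Delta_\sigma(\varphi+\varphi_*),\qquad D(f)=2\iint\Phi r^{-2}\frac{|\na_\sigma F|^2}{F}\,dvdv_* .
\]
In particular $K\varphi$ has mean zero on each sphere. Under the hypothesis of (1), formula \eqref{weak} gives $|K\varphi|\lesssim\Phi E^{N-2}$.

{\it Step 1: The spheres $r\le E/2$.} Here $\min(\lr v,\lr{v_*})\ge E/5$, so all pairs are near and none is far. By Lemma \ref{unc}(2),
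\begin{equation}\label{sph}
\Big|\int_{\Sp}FK\varphi\,d\sigma\Big|\lesssim\Phi E^{N-2}\sqrt{SI}=\big(\Phi r^{-2}I\big)^{1/2}\Big(\Phi E^{2N-4}\int_{\Sp}Fz_1^2\,d\sigma\Big)^{1/2}.
\end{equation}
Since $\gamma\ge-2$, we have $\Phi E^{2N-4}\lesssim E^{N+q}$. By the Cauchy--Schwarz inequality in $(Z,r)$, these spheres contribute $O(\mathfrak g)$. The same computation on all spheres, with $2$ in place of $N$, proves (3).

{\it Step 2: The spheres $r>E/2$.} Let $\chi_0$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Apply Lemma \ref{unc}(1) with
\[
\chi=\chi_0\big(\lr v/(\vartheta E)\big)\,\chi_0\big(\lr{v_*}/(\vartheta E)\big).
\]
Then $|\na_\sigma\chi|\lesssim1$, $\chi$ is supported on near pairs, and $\chi=1$ on pairs that are not far. So the latter contribute at most $C\Phi E^{N-2}(S+\sqrt{SI})$. The second term is treated as in \eqref{sph}. For the first we use $\Phi r^{-2}E^{N-2}\lesssim E^q$. Both give $O(\mathfrak g)$.

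{\it Step 3: Far pairs.} These contribute $O(\mathfrak f)$, which proves (1). For (2), suppose $\lr{v_*}\le\vartheta E$. Then $|\Pi v|=|\Pi v_*|\le\vartheta E$ and $z\cdot v/|z|^2=1+O(\vartheta)$. Hence
\[
K\lr v^N=N\Phi E^{N-2}\big(2-4+O_N(\vartheta)\big).
\]
We fix $\vartheta$ so that this is at most $-N\Phi E^{N-2}$. For far pairs with $|z|\le4/\eps$ we have $\Phi\gtrsim E^{\gamma+2}$, and (2) follows.
\end{proof}

\subsection{Lower bounds for the collision operator}
The next lemma adapts an argument of Desvillettes and Villani \cite{DV0}. We renormalize the collision partner, so that no upper bound on $\rho$ is needed.

\begin{lem}\label{lower}
Let $0<\lambda<1$. Suppose that $\lambda\le f\le1/\lambda$ on a subset of $B_{1/\lambda}$ of measure at least $\lambda^2$. Then for $R\ge1$ and $\eps\le\eps(\lambda,R)$,
\[
A[f]\ge c_\lambda R^{-2}\,\mathrm{Id}\ \text{ on }B_R,\qquad \int_{B_R}\frac{|\na f|^2}{f}\,dv\le C_\lambda R^{10}\big(D(f)+\rho\big).
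\]
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function equal to $1$ on $B_{1/\lambda}$. Put $g=\chi f/(1+f)^2$, so that $g\le\min(f,1)$.

Let $v\in B_R$ and $|\xi|=1$. Half of the given set lies at distance at least $r_\lambda>0$ from the line $v+\R\xi$. There $g_*\ge c_\lambda$ and $a(z)\xi\cdot\xi=|z|^\gamma|z\wedge\xi|^2\ge c_\lambda R^{-2}$. So $A[f]\ge A[g]\ge c_\lambda R^{-2}\,\mathrm{Id}$.

Since $g\na\log f=\chi\na\frac f{1+f}$, we have
\[
A[g]\na\log f=\int g_*\,a\,(\na\log f-\na_*\log f_*)\,dv_*+\int\chi_*\,a\,\na_*\frac{f_*}{1+f_*}\,dv_* .
\]
The last term is $O(R^3)$ after an integration by parts. The square of the first term on the right is at most
\[
C_\lambda R^3\int f_*\Phi\,|\Pi(\na\log f-\na_*\log f_*)|^2dv_* .
\]
Square the identity, multiply by $f$ and integrate over $B_R$.
\end{proof}

\subsection{Interaction estimate for the transport equation}
The following is Bony's estimate \cite{Bo,Ce}, with source terms.

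\begin{lem}\label{bony}
Let $I$ be a bounded time interval, and let $g,h\ge0$ be bounded and rapidly decaying in $v$. Suppose that
\[
s^i_g:=\pa_t\int v_1^ig\,dv+\pa_x\int v_1^{i+1}g\,dv\in L^1(I\times\TT)\qquad(i=0,1),
\]
and likewise for $h$. Put $|g|_i=\sup_I\|v_1^ig\|_{L^1_{x,v}}$. Then
\begin{multline*}
\Big|\int_I\!\int_\TT\!\iint z_1^2\,g(t,x,v)\Big(h(t,x,v_*)-\int_\TT h(t,y,v_*)\,dy\Big)dvdv_*dxdt\Big|\\
\le\sum_{i=0,1}\Big(\big(|g|_i+\|s^i_g\|_{L^1}\big)|h|_{1-i}+|g|_i\|s_h^{1-i}\|_{L^1}\Big).
\end{multline*}
\end{lem}

\begin{proof}
Let $\Gamma$ be the periodic function equal to $\frac12-x$ on $(0,1)$. Then $|\Gamma|\le\frac12$ and $\Gamma'=\delta_0-1$. Differentiate
\[
\int\Gamma(x-y)\,z_1\,g(t,x,v)h(t,y,v_*)\,dxdydvdv_*
\]
in time and integrate over $I$. The transport terms give the left-hand side. The end points and the sources are bounded by the right-hand side. The computation is justified by mollifying $\Gamma$.
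\end{proof}

\section{{\it A priori} estimates for the approximate equation}

\subsection{The approximate equation}
With the regularized kernel, we solve
\begin{equation}\label{app}
\cT f=Q(f,f)+\eps\Delta f-\kappa f,\qquad\kappa=\eps(1+\rho)^2\lr v^2,
\end{equation}
with the datum $f_0^\eps=\min(f_0,1/\eps)\one_{|v|\le1/\eps}+\eps M$. The moments and the entropy of $f_0^\eps$ converge to those of $f_0$. We use absorption instead of the usual normalization of $Q$, because normalization would switch off the collisions in dense layers.

\begin{lem}\label{exist}
Equation \eqref{app} has a global solution. On bounded time intervals it satisfies
\[
c\,e^{-C|v|^2}\le f\le C_k\lr v^{-k},\qquad \lr v^k\na f\in L^2_{t,x,v}
\]
for all $k$, with constants depending on $\eps$.
\end{lem}

\begin{proof}
Let $0\le g\le C_4e^{C_4t}\lr v^{-4}$, and consider the linear equation
\[
\cT f=Q(g,f)+\eps\Delta f-\eps(1+\rho_g)^2\lr v^2f .
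\]
It is uniformly elliptic in $v$, and $A[g],b[g],c[g]$ are bounded by $C_\eps\rho_g$. By the standard variational theory (see \cite{Deg}), it has a unique solution with $\na f\in L^2$. The chain rule and the comparison principle hold for this solution.

The quantity $C_{\eps,k}(1+\rho_g)-\eps(1+\rho_g)^2$ is bounded above independently of $g$. So $C_ke^{C_kt}\lr v^{-k}$ is a supersolution, with $C_k$ independent of $g$. By hypoellipticity \cite{Bou}, the map $g\mapsto f$ is continuous and compact in $L^1$ on bounded time intervals. Schauder's theorem gives a fixed point, and we continue it on successive intervals. The lower bound follows by comparison with $c\,e^{-\beta(t)\lr v^2}$, where $\beta'=C(1+\beta)$. The weighted energy estimate gives the bound on $\na f$.
\end{proof}

\begin{lem}\label{entr}
Fix $T>0$. As $\eps\to0$, uniformly for $t\le T$,
\[
H(f(t)|M)+\int_0^t\!\!\int D(f)\le H(f_0|M)+o(1),\qquad \int_0^T\!\!\iint\kappa f=o(1).
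\]
Moreover $m_2(t)+\int_0^t\!\iint\kappa f\lr v^2\le4+o(1)$.
\end{lem}

\begin{proof}
The last bound follows by testing \eqref{app} with $\lr v^2$. It implies $\eps\int_0^T\!\int\rho^3\lesssim1$. By H\"older's inequality, $\int_0^T\!\iint\kappa M=o(1)$.

Now test with $\log(f/M)$ and use $f\log(M/f)\le M$. This gives
\[
H(f(t)|M)+\int_0^t\!\!\int D(f)+\int_0^t\!\!\iint\kappa f\log_+\frac fM\le H(f_0|M)+o(1).
\]
Hence $\int_0^T\!\iint\kappa f\le L\int_0^T\!\iint\kappa M+C/\log L$ for every $L>1$. Let $\eps\to0$ and then $L\to\infty$.
\end{proof}

\subsection{$L^1$ moment estimates}

\begin{prop}\label{moments}
Let $N\ge4$, $q=N+\gamma-2$ and $T>0$. If $\eps$ is small enough, then on every interval $I=[t_0,t_1]\subset[0,T]$,
\[
\sup_Im_N+\int_Im_q\,dt+\int_I\!\int\pr{z_1^2E^q}\,dxdt+\int_I\!\iint\kappa f\lr v^N\le C\big(m_N(t_0)+1+|I|\big),
\]
with $C=C(N,\gamma,H_0)$.
\end{prop}

\begin{proof}
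Let $d=\int_I\!\int D(f)$. We may assume $d\le d_0$, for a constant $d_0=d_0(N,\gamma,H_0)$ chosen below. Indeed, by Lemma \ref{entr}, any $I$ splits into at most $1+(H_0+1)/d_0$ such intervals, and we can iterate the estimate. Set
\[
\mathcal F=\int_I\!\int\mathfrak f,\quad\mathcal G=\int_I\!\int\mathfrak g,\quad\mathcal K=\int_I\!\iint\kappa f\lr v^N,\quad\mathcal P=\int_I\!\iint f\lr v^q\lr{v_1}^2,
\]
and $\mathcal X=\sup_Im_N+\mathcal F+\mathcal G+\mathcal K+\mathcal P$. This is finite by Lemma \ref{exist}. The left-hand side of the proposition is $O(\mathcal X)$.

{\it Step 1: Friction.} In a far pair with $|z|>4/\eps$, the faster particle has $\lr v\ge2/\eps$. For it $\kappa\ge\rho\lr v$ and $E^{N+\gamma}\lesssim\lr v^{N+1}$. So these pairs contribute $O(\mathcal K)$ to $\mathcal F$.

Test \eqref{app} with $\lr v^N$ and apply Lemma \ref{upper}(2). The diffusion gives $O(\eps T\sup_Im_N)$, which is absorbed. We obtain
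\begin{equation}\label{s1}
\sup_Im_N+\mathcal F+\mathcal K\lesssim m_N(t_0)+\mathcal G .
\end{equation}
Let $s_\varphi=\int\varphi\,\cT f\,dv$. If $|\varphi|\lesssim\lr v^N$ and $|\na^2\varphi|\lesssim\lr v^{N-2}$, then Lemma \ref{upper}(1) gives the pointwise bound
\begin{equation}\label{src}
|s_\varphi|\lesssim\mathfrak s:=\mathfrak f+\mathfrak g+\int(\eps+\kappa)f\lr v^Ndv,\qquad\int_I\!\int\mathfrak s\lesssim m_N(t_0)+\mathcal G .
\end{equation}

{\it Step 2: Fast particles meet the rest of the gas.} The total mass is at least $\frac12$, and the energy and entropy are bounded. So the mass cannot concentrate near a plane $\{v_{*1}=\text{const}\}$, and
\[
\iint z_1^2f(t,y,v_*)\,dv_*dy\ge c(H_0)\lr{v_1}^2 .
\]
Apply Lemma \ref{bony} with $g=\lr v^qf$ and $h=f$. Since $q+1\le N$, the sources of $g$ are covered by \eqref{src}. The sources of $h$ come only from the absorption and are $O(1)$ in $L^1$. Therefore
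\[
\mathcal P\lesssim\int_I\!\int\pr{z_1^2\lr v^q}+m_N(t_0)+\mathcal G .
\]
The first term on the right is $O(\mathcal F+\mathcal G)$. Together with \eqref{s1}, this gives
\begin{equation}\label{s2}
\mathcal X\lesssim m_N(t_0)+\mathcal G .
\end{equation}

{\it Step 3: Particles of comparable speeds.} Let $\zeta\ge0$ be smooth, equal to $1$ on $[1,4/\vartheta]$ and supported in $[\frac12,8/\vartheta]$. For $R=1,2,4,\dots$ put $\zeta_R=\zeta(\lr v/R)$ and
\[
n_R=\sup_I\iint f\zeta_R,\qquad b_R=\int_I\!\int\pr{z_1^2\,\zeta_R(v)\zeta_R(v_*)}.
\]
For every near pair there is an $R$, comparable to $E$, with $\zeta_R(v)=\zeta_R(v_*)=1$. Hence
\begin{equation}\label{G}
\mathcal G\lesssim\sum_RR^qb_R+\sqrt d\,\Big(\sum_RR^{N+q}b_R\Big)^{1/2}.
\end{equation}

The supports of the $\zeta_R$ have bounded overlap. So \eqref{src} applies to $\sum\pm R^N\zeta_R$ and to $\sum\pm R^{N-1}v_1\zeta_R$, for any choice of signs. Choosing the signs at each $(t,x)$, we get
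\[
\sum_R\big(R^N\|s_{\zeta_R}\|_{L^1}+R^{N-1}\|s_{v_1\zeta_R}\|_{L^1}\big)\lesssim\mathcal X .
\]
Since $n_R\le\iint f(t_0)\zeta_R+\|s_{\zeta_R}\|_{L^1}$, it follows that $\sum_RR^Nn_R\lesssim\mathcal X$.

Now Lemma \ref{bony}, with $g=h=\zeta_Rf$, gives
\[
b_R\lesssim n_R\Big(\int_I\!\iint f\zeta_Rv_1^2+R^{1-N}\mathcal X\Big)\lesssim n_RR^{-q}\mathcal X .
\]
In the last step we used $q\le N-1$, that is, $\gamma\le1$. Consequently
\[
\sum_RR^{N+q}b_R\lesssim\mathcal X^2,\qquad\sum_{R\ge R_0}R^qb_R\lesssim R_0^{-2}\mathcal X,
\]
the second bound because the energy gives $n_R\lesssim R^{-2}$. For $R<R_0$ we use Lemma \ref{bony} with $g=h=f$, which gives $b_R\lesssim1+|I|$.

{\it Step 4: Closing the estimate.} By \eqref{s2} and \eqref{G},
\[
\mathcal X\lesssim m_N(t_0)+\big(R_0^{-2}+\sqrt{d_0}\big)\mathcal X+C(R_0)(1+|I|).
\]
We conclude by taking $R_0$ large and $d_0$ small.
\end{proof}

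By interpolation with Lemma \ref{entr}, for all $N$ and $T$,
\begin{equation}\label{abs}
\int_0^T\!\!\iint\kappa f\lr v^N\to0\qquad\text{as }\eps\to0 .
\end{equation}

\section{Global existence for the Landau equation}

\subsection{Strong compactness}
We follow Lions \cite{Li} and Villani \cite{Vi}. For $\beta$ as in Definition \ref{def}, a solution of \eqref{app} satisfies
\begin{multline}\label{renapp}
\cT\beta(f)=Q(f,\beta(f))+c[f](f\beta'-\beta)+\eps\Delta\beta(f)\\
-\beta''(A[f]+\eps\,\mathrm{Id})\na f\cdot\na f-\kappa f\beta' ,
\end{multline}
where $Q(f,\beta)=\na^2:(A[f]\beta)-2\na\cdot(b[f]\beta)$.

\begin{lem}\label{comp}
Let $f_n$ solve \eqref{app} with $\eps_n\to0$ on a bounded interval $I$. Suppose that
\[
\sup_I\big(H(f_n|M)+m_4\big)+\int_I\!\int D(f_n)+\int_I\!\iint\kappa_nf_n
\]
is bounded. Then a subsequence converges in $L^1(I\times\TT\times\R^3)$ to some $f$. For almost every $(t,x)$, we have $\sqrt f\in H^1_{loc}$ and $D(f)\le\liminf D(f_n)$.
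\end{lem}

\begin{proof}
The sequence is equi-integrable and tight. The coefficients $A[f_n]$, $b[f_n]$, $c[f_n]$ are bounded in $L^\infty_tL^1_{loc}$. Testing \eqref{renapp} with a cutoff function bounds its quadratic term in $L^1_{loc}$, since that term has a sign. By Theorem \ref{avg}, the velocity averages of $\beta(f_n)$ are compact in $L^1_{loc}$. Letting $\delta\to0$, the same holds for the averages of $f_n$.

Fix $\varrho>0$. Consider the points $(t,x)$ where
\[
\rho_n\ge\varrho,\qquad D(f_n)+\int f_n\big(\lr v^2+|\log f_n|\big)dv\le1/\varrho .
\]
There Lemma \ref{lower} applies with $\lambda=\lambda(\varrho)$, and it bounds $\sqrt{f_n}$ in $H^1(B_R)$ for large $n$. By equi-integrability, the remaining points carry a mass that tends to zero with $\varrho$, uniformly in $n$. So mollification in $v$ approximates $f_n$ in $L^1$, uniformly in $n$. With the compactness of the averages, this gives strong compactness.

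Along a subsequence, $\lr v^3f_n(t,x,\cdot)$ converges in $L^1(\R^3)$ for almost every $(t,x)$. The last assertions follow from Lemma \ref{lower} and from the convexity of $D$ as a function of $ff_*$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
By Lemma \ref{entr}, Proposition \ref{moments} and Lemma \ref{comp}, there are solutions $f_n$ of \eqref{app}, with $\eps_n\to0$, which converge to some $f$. The convergence holds almost everywhere, and in $L^1$ with any polynomial weight on bounded time intervals.

The coefficients $A,b,c$ converge in $L^1_{loc}$. So we can pass to the limit in \eqref{renapp}, using lower semicontinuity in $v$ and Fatou's lemma in $(t,x)$ for the quadratic term. This gives \eqref{ren}.

Let $\varphi\ge0$ be a test function of $(x,v)$, and let $t_1<t_2$. By \eqref{renapp},
\[
\iint\beta(f_n(t_2))\varphi-\iint\beta(f_n(t_1))\varphi\ge-C_{\delta,\varphi}(t_2-t_1)-o(1).
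\]
The difference $f_n-\beta(f_n)$ is uniformly small in $L^1$ for small $\delta$. The mass is tight and constant up to $o(1)$, so a one-sided bound of this kind for all $\varphi$ is also two-sided. Thus $t\mapsto f_n(t)$ is asymptotically equicontinuous in the weak topology of $L^1$. Hence $f$ is weakly continuous, $f(0)=f_0$, and $f_n(t)\rightharpoonup f(t)$ for every $t$. All moments converge at every time, because higher ones are bounded.

The conservation laws follow from \eqref{app} and \eqref{abs}. Assertions (2) and (3) follow from Lemma \ref{entr} and Proposition \ref{moments}. \qed

\medskip
In the rest of the paper, $f_n$ and $f$ denote this sequence and its limit, and $-2<\gamma\le1$.

\section{From integral to pointwise bounds}

For $k\ge10$ and $R_1\ge1$, let
\[
\omega=\lr v^{-10}\lr{v/R_1}^{10-k}.
\]
Uniformly in $R_1$, we have $\lr v^{-k}\le\omega\le\lr v^{-10}$ and $|\na\omega|+|\na^2\omega|\lesssim\omega$.

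\begin{prop}\label{DG}
For each $k\ge10$ there is $N=N(k,\gamma)\ge10$ with the following property. For $0<\eta\le\eta_*$ and $C_1>0$, there is $\delta_*=\delta_*(k,\eta,\gamma,H_0,C_1)>0$, independent of $R_1$, such that if
\[
m_N(t_0)\le C_1,\qquad\int_{t_0}^{t_0+1}\!\!\iint\Big(|f-M|-\frac\eta2\omega\Big)_+\lr v^5\le\delta_*,
\]
then $|f-M|\le\eta\omega$ almost everywhere for $t\in[t_0+\frac12,t_0+1]$.
\end{prop}

\begin{proof}
Shift time so that $t_0=0$. Put $\theta_j=\eta(1-2^{-j-1})$ and $t_j=\frac12(1-2^{-j})$, and define
\[
Y_j=\int_{t_j}^1\!\iint\big(|f-M|-\theta_j\omega\big)_+\lr v^5 .
\]
We must show that $Y_j\to0$. Fix $j$ and suppose that $Y:=Y_j$ is positive and small.

We work with $f_n$ for large $n$ and drop the index. Let $G=(f-M)/\omega$ and $u=\omega(|G|-\theta_j)_+$. By Proposition \ref{moments} and \eqref{abs},
\[
\sup_{[0,1]}m_N\lesssim1,\qquad\int_{t_j}^1\!\iint u\lr v^5\le2Y,\qquad\int_0^1\!\iint\kappa f\lr v^2\le Y .
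\]
In this proof the implied constants may grow like $C^j$. The exponent $C_0$ may change from line to line but depends only on $k$.

{\it Step 1: The equation for the excess.} Let $J=[\lambda',\lambda'']$ with $\eta/2\le\lambda'<\lambda''\le2\lambda'$. Define
\[
\beta_J(y)=\frac1{|J|}\int_J(|y|-\lambda)_+d\lambda,\qquad u_J=\omega\beta_J(G),
\]
and
\[
\mu_J=\frac{\one_{|G|\in J}}{|J|}\,\omega\,(A[f]+\eps\,\mathrm{Id})\na G\cdot\na G\ge0 .
\]
Write $\mathcal L=Q(f,\cdot)+\eps\Delta$. The chain rule gives
\begin{equation}\label{exc}
\cT u_J=\mathcal Lu_J-\mu_J+S_J,\qquad S_J=(G\beta_J'-\beta_J)\mathcal L\omega+\beta_J'(\mathcal LM-\kappa f).
\end{equation}
With $\mathfrak c[g]=(|\cdot|^\gamma+|\cdot|^{\gamma+2})*_vg$, we have
\begin{equation}\label{S}
|S_J|\lesssim\lambda'\one_{|G|>\lambda'}\,\omega\,(1+\mathfrak c[f])+\kappa f .
\end{equation}
We shall use that $1+\mathfrak c[\omega]\lesssim\lr v^3$ and $\int\omega\lr v^2\mathfrak c[g]\,dv\lesssim\int g\lr v^3dv$.

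Divide $[\theta_j,\theta_{j+1}]$ into four equal parts by the points $\theta_j=\lambda_0<\lambda_1<\dots<\lambda_4=\theta_{j+1}$. Put
\[
u'=u_{[\lambda_1,\lambda_2]},\qquad u''=\omega(|G|-\lambda_4)_+,\qquad\rho'=\int u'dv,\qquad\mathcal I=\iint z_1^2u'u'_*\,dvdv_* .
\]
Then $u''\le u'\le u$, and
\begin{equation}\label{lev}
|f-u'|\lesssim\omega,\qquad\omega\one_{|G|>\lambda_1}\lesssim u,\qquad(f+\omega|G|)\one_{|G|>\lambda_3}\lesssim u' .
\end{equation}

{\it Step 2: Estimates in $L^1$.} Choose $\tau\in[t_j,t_{j+1}]$ with $\iint u(\tau)\lr v^2\lesssim Y$. From now on all time integrals are over $[\tau,1]$.

For $\varphi=1,v_1,\lr v^2$ we have $\int Q(u',u')\varphi\,dv=0$. So, by \eqref{lev},
\[
\Big|\int Q(f,u')\varphi\,dv\Big|=\Big|\int u'\big(A[f-u']:\na^2\varphi+2b[f-u']\cdot\na\varphi\big)dv\Big|\lesssim\int u\lr v^3dv .
\]
By \eqref{S} and \eqref{lev}, $\iiint|S_{[\lambda_1,\lambda_2]}|\lr v^2\lesssim Y$. Testing \eqref{exc} with $\lr v^2$ therefore gives
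\[
\sup_{[\tau,1]}\iint u'\lr v^2+\iiint\mu_{[\lambda_1,\lambda_2]}\lr v^2\lesssim Y .
\]
Thus both sources of $u'$ in Lemma \ref{bony} are $O(Y)$ in $L^1$, and that lemma yields
\begin{equation}\label{IY}
\iint\mathcal I\,dxdt\lesssim Y^2 .
\end{equation}

Next we estimate the dissipation at higher levels. Let $J_0=[\lambda_3,\lambda_4]$ and $J_i=[2^{i-1}\lambda_4,2^i\lambda_4]$ for $i\ge1$. Fix
\[
\nu=\frac{\gamma+2}{40}\in\Big(0,\frac3{40}\Big],\qquad p=\frac15+\nu .
\]
Then $3p<1$ and $5p<3+\gamma$. We claim that
\begin{equation}\label{muY}
\iiint\mu_{J_i}\lesssim Y+2^{i(1-p)}Y^{1+p}.
\end{equation}

Let $\lambda$ be the left end point of $J_i$, and test \eqref{exc} with $1$. Since $f\le C\omega+u'$, every term is $O(Y)$ except the integral in $(t,x)$ of
\[
Z_i=\lambda\iint\omega\one_{|G|>\lambda}\,u'_*\,(|z|^\gamma+|z|^{\gamma+2})\,dvdv_* .
\]
We have $\omega\one_{|G|>\lambda}\lesssim u'/\lambda$ by \eqref{lev}. So H\"older's inequality gives
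\begin{align*}
Z_i&\lesssim\lambda\Big(\frac{\mathcal I}\lambda\Big)^p\Big(\iint\omega u'_*\,|z_1|^{-\frac{2p}{1-p}}(|z|^\gamma+|z|^{\gamma+2})^{\frac1{1-p}}dvdv_*\Big)^{1-p}\\
&\lesssim\lambda^{1-p}\,\mathcal I^p\Big(\int u\lr v^5dv\Big)^{1-p}.
\end{align*}
The integral in $v$ converges near $z_1=0$ because $3p<1$, and near $z=0$ because $5p<3+\gamma$. Now \eqref{IY} and H\"older's inequality in $(t,x)$ prove \eqref{muY}.

{\it Step 3: The gain at a fixed point $(t,x)$.} Let $R\ge1$, and set
\[
\delta=Y^{1/6},\qquad P=Y^{-\nu},\qquad L=2^{i_*}\ \text{ with }\ L\le Y^{-3/2-3\nu}<2L .
\]
We bound $\int_{B_R}u''dv$ in three cases.

{\it Case 1: The set $\Omega=\{|G|>\lambda_3\}\cap B_R$ has measure greater than $\delta$.} On $\Omega$ we have $u'\gtrsim R^{-k}$. For every $v$ we have $\int_\Omega z_1^2dv_*\gtrsim\delta^3R^{-4}$. Hence
\begin{equation}\label{c1}
\int u''dv\le\rho'\lesssim R^{C_0}\delta^{-3}\,\mathcal I .
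\end{equation}

In the other two cases $|\Omega|\le\delta$. Since $\eta\le\eta_*$, we then have $M/2\le f\le2M$ on at least half of $B_1$. By Lemma \ref{lower}, $A[f]\gtrsim R^{-2}\,\mathrm{Id}$ on $B_{2R}$, and
\[
\mathcal S:=1+\int_{B_{2R}}\Big(\frac{|\na f|^2}f+f\Big)dv\lesssim R^{C_0}\big(1+D(f)+\rho\big).
\]
The integral of $1+D(f)+\rho$ over $[0,1]\times\TT$ is bounded.

{\it Case 2: $|\Omega|\le\delta$ and $\rho'\ge P$.} Let $\bar v$ be the mean of $v_1$ with respect to $u'$. Then $\int(v_1-\bar v)^2u'dv=\mathcal I/(2\rho')$. Let $\chi$ be a cutoff function between $B_R$ and $B_{2R}$. We have
\[
|\na u''|+u''\lesssim\one_{|G|>\lambda_4}(|\na f|+f+\omega).
\]
So \eqref{lev} and the Cauchy--Schwarz inequality give
\begin{equation}\label{c2}
\int_{B_R}u''\le-\int(v_1-\bar v)\,\pa_{v_1}(\chi u'')\lesssim\Big(\mathcal S\int(v_1-\bar v)^2u'\Big)^{1/2}\le\Big(\frac{\mathcal S\,\mathcal I}P\Big)^{1/2}.
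\end{equation}

{\it Case 3: $|\Omega|\le\delta$ and $\rho'<P$.} Let $\Omega_i=\{|G|\ge2^i\lambda_4\}\cap B_R$. By \eqref{lev},
\[
|\Omega_i|\lesssim\min\big(\delta,R^k2^{-i}P\big).
\]
Since $L$ is large, $G>0$ and $u''\le f$ on $\Omega_{i_*}$. Sobolev's inequality for $\sqrt f$ then gives
\[
\int_{\Omega_{i_*}}u''\le\|f\|_{L^3(B_R)}|\Omega_{i_*}|^{2/3}\lesssim R^{C_0}\mathcal S\,(P/L)^{2/3}.
\]

For $i<i_*$, let $w_i=|\beta_{J_i}'(G)|$. This function takes values in $[0,1]$ and equals $1$ on $\Omega_i$. Since $|J_i|\gtrsim2^i$, the ellipticity of $A[f]$ and \eqref{lev} give
\[
|\Omega_i|^{1/3}\lesssim\int_{B_R}\big(|\na w_i|^2+w_i^2\big)\lesssim R^{C_0}2^{-i}\Big(\int\mu_{J_i}dv+\rho'\Big).
\]
On $\Omega_i\setminus\Omega_{i+1}$ we have $u''\lesssim2^i$. Writing $|\Omega_i|=|\Omega_i|^{1/3}|\Omega_i|^{2/3}$ and summing,
\begin{equation}\label{c3}
\int_{B_R}u''\lesssim R^{C_0}\Big[\mathcal S\Big(\frac PL\Big)^{2/3}+\sum_{0\le i<i_*}\min\big(\delta,2^{-i}P\big)^{2/3}\Big(\int\mu_{J_i}dv+\rho'\Big)\Big].
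\end{equation}

{\it Step 4: Iteration.} Integrate \eqref{c1}, \eqref{c2} and \eqref{c3} in $(t,x)$, and use \eqref{IY} and \eqref{muY}. This gives
\begin{multline*}
\iint\!\!\int_{B_R}u''\lesssim R^{C_0}\Big[\delta^{-3}Y^2+P^{-1/2}Y+(P/L)^{2/3}\\
+\delta^{2/3}Y\log L+P^{2/3}L^{1/3-p}Y^{1+p}\Big].
\end{multline*}
Up to the logarithm, the five terms in the bracket are powers of $Y$ with exponents
\[
\tfrac32,\qquad1+\tfrac\nu2,\qquad1+\tfrac43\nu,\qquad\tfrac{10}9,\qquad1+\tfrac{43}{30}\nu+3\nu^2 .
\]
So the bracket is $O(Y^{1+\nu/2})$. The region $|v|>R$ contributes $O(R^{5-N})$ to $Y_{j+1}$. Letting $n\to\infty$,
\[
Y_{j+1}\le C^{j+1}\big(R^{C_0}Y_j^{1+\nu/2}+R^{5-N}\big).
\]
Take $R=Y_j^{-2/(N-5)}$, with $N\ge10$ so large that $2C_0/(N-5)\le\nu/4$. Then
\[
Y_{j+1}\le2C^{j+1}Y_j^{1+\nu/4}.
\]
The sequence $Y_j$ is non-increasing and $Y_0\le\delta_*$. Hence $Y_j\to0$ if $\delta_*$ is small enough.
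\end{proof}

\section{Global dynamics of the Landau equation}

\subsection{Small dissipation implies closeness to the equilibrium}
For a time interval $I$, put
\[
\mathcal D(I)=\liminf_{n\to\infty}\int_I\!\int D(f_n)\,dxdt .
\]
By Lemma \ref{entr}, the sum of $\mathcal D(I)$ over non-overlapping intervals is at most $H_0$.

\begin{lem}\label{relax}
For $C_1,\delta>0$ there is $d=d(\gamma,H_0,C_1,\delta)>0$ such that, if $m_8(t_0)\le C_1$ and $\mathcal D([t_0,t_0+2])\le d$, then
\[
\int_{t_0}^{t_0+2}\!\!\iint|f-M|\lr v^5\le\delta .
\]
\end{lem}

\begin{proof}
Suppose not. A diagonal choice and a time shift give solutions $g_l$ of \eqref{app} on $[0,2]$, with $\eps_l\to0$, which stay at distance at least $\delta/2$ from $M$ in this norm. Their dissipation and absorbed mass tend to $0$, and their total mass, momentum and energy tend to \eqref{norm}. Their entropies are bounded. By Proposition \ref{moments}, so are $\sup m_8$ and $\iint\pr{z_1^2E^3}\,dxdt$.

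By Lemma \ref{comp}, a subsequence converges in $L^1(\lr v^5)$ to some $g$ with $D(g)=0$. So $g(t,x,\cdot)$ is Maxwellian or zero for almost every $(t,x)$. By Lemma \ref{upper}(3), the collision terms tend to zero in distributions, so $\cT g=0$. Theorem \ref{rig} and \eqref{norm} give $g=M$, a contradiction.
\end{proof}

\subsection{The classical regime}

\begin{lem}\label{class}
Suppose that $|f-M|\le\frac14\eta_*\lr v^{-10}$ almost everywhere for $t_1<t<t^*$, where $t_1+1<t^*\le\infty$. Then on $(t_1+\frac12,t^*)$, $f$ is a smooth solution whose derivatives all decay rapidly in $v$, and $H(f(t)|M)$ is non-increasing. Moreover, for $k\ge10$ and $t_1+\frac12<t_2\le t<t^*$,
\begin{equation}\label{bar}
\|\lr v^kf(t)\|_{L^\infty}\le C(k,\gamma)\big(1+\|\lr v^kf(t_2)\|_{L^\infty}\big).
\end{equation}
\end{lem}

\begin{proof}
{\it Step 1: The defect vanishes.} Now $f$ is bounded, and $A[f]$ is locally bounded and elliptic. So Definition \ref{def} gives $\na f\in L^2_{loc}$. Letting $\delta\to0$ in \eqref{ren} shows that $\cT f-Q(f,f)$ is a non-negative measure. We test it with cutoff functions increasing to $1$. Since mass is conserved, the measure is zero.

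{\it Step 2: Rapid decay.} Fix $k$ and a bounded subinterval of $[t_1,t^*]$. By \eqref{mom}, all moments are bounded on it. The function $(|f-M|-\frac12\eta_*\omega)_+\lr v^5$ is at most $\lr v^{-5}$, and it vanishes where $\lr{v/R_1}^{k-10}\le2$. So its integral tends to $0$ as $R_1\to\infty$. Proposition \ref{DG} then gives $f\le C\lr v^{-k}$ for $t>t_1+\frac12$, locally uniformly in time. Smoothness follows from Theorem \ref{smooth}, and the $H$-theorem holds for such solutions.

{\it Step 3: A barrier.} This step uses a barrier argument of the type found in \cite{CSS}. Let $\Lambda=\lr v^{-k}$. We have $\rho\ge\frac12$ and, uniformly as $|v|\to\infty$,
\begin{gather*}
\operatorname{tr}A[f]=2\rho|v|^{\gamma+2}(1+o(1)),\qquad c[f]=2(\gamma+3)\rho|v|^\gamma(1+o(1)),\\
A[f]v\cdot v=O(|v|^{\gamma+2}).
\end{gather*}
The last bound uses $\Pi v=\Pi v_*$. Therefore
\[
Q(f,\Lambda)=2\rho|v|^\gamma\Lambda\,\big(\gamma+3-k+o(1)\big)\le0\qquad\text{for }|v|\ge R_k .
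\]
Choose $C'$ so that $f\le C'\Lambda$ at time $t_2$, and at all times on $B_{R_k}$. Kato's inequality gives
\[
\frac d{dt}\iint(f-C'\Lambda)_+\le C'\iint_{f>C'\Lambda}Q(f,\Lambda)\le0,
\]
and \eqref{bar} follows.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
With $N(\cdot)$ from Proposition \ref{DG}, set
\[
N_0=N(10,\gamma),\qquad k_1=N_0+4,\qquad N_1=N(k_1,\gamma),\qquad N_*=N_1+4 .
\]
Let $\eta'\le\eta_*/4$ be a small constant. It will be fixed in Step 2, in terms of $\gamma$ and $H_0$ only.

{\it Step 1: A good time interval.} By \eqref{mom} with $N=N_*$, we have $\int_0^{3l}m_{N_1}dt\lesssim l$ for every integer $l\ge1$. So at least half of the intervals $[3i,3i+1]$ with $0\le i<l$ contain a time $t_0$ with $m_{N_1}(t_0)\le C_2$. Here $C_2$ is independent of $l$. For one of these indices, $\mathcal D([3i,3i+3])\le2H_0/l$. By Proposition \ref{moments}, $m_{N_1}\le C_3$ on $[t_0,t_0+2]$.

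Take $l$ so large that Lemma \ref{relax} applies with $\delta=\delta_*(k_1,\eta',\gamma,H_0,C_3)$. Apply Proposition \ref{DG}, with $R_1=1$, on the unit subintervals of $[t_0,t_0+2]$. With $t_1=t_0+\frac12$, we get
\begin{equation}\label{good}
|f-M|\le\eta'\lr v^{-k_1}\qquad\text{for }t\in[t_1,t_1+\tfrac32].
\end{equation}
We put $T_*=3l+3$.

{\it Step 2: Persistence.} Let $t^*$ be the supremum of the times $t$ such that $|f-M|\le\frac14\eta_*\lr v^{-10}$ on $[t_1,t]$. Then $t^*\ge t_1+\frac32$.

Apply Lemma \ref{class} with $t_2=t_1+1$. By \eqref{good} and \eqref{bar}, $f\le C\lr v^{-k_1}$ on $[t_1,t^*)$. So $m_{N_0}\le C_1$ there, with $C_1$ depending only on $\gamma$.

By \eqref{good} and dominated convergence, $H(f(t_2)|M)\to0$ as $\eta'\to0$. The entropy does not increase on $[t_2,t^*)$. So the Csisz\'ar--Kullback--Pinsker inequality gives
\[
\sup_{[t_1,t^*)}\|f-M\|_{L^1}\le e(\eta'),\qquad e(\eta')\to0\ \text{ as }\eta'\to0 .
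\]

Suppose that $t^*<\infty$, and let $I=[t^*-1+\tau,t^*+\tau]$ with $0<\tau<\frac12$. By Proposition \ref{moments}, $m_{N_0}\le C(\gamma,H_0)$ on $I$. Since $N_0\ge10$, the Cauchy--Schwarz inequality gives
\[
\int_I\!\iint|f-M|\lr v^5\le C(\gamma,H_0)\big(e(\eta')+2\tau\big)^{1/2}.
\]
Fix $\eta'$ and $\tau$ so that this is at most $\delta_*(10,\eta_*/4,\gamma,H_0,C_1)$. Then Proposition \ref{DG} extends the bound defining $t^*$ up to $t^*+\tau$, a contradiction. Hence $t^*=\infty$.

{\it Step 3: Uniform bounds and convergence.} By \eqref{bar}, $\lr v^kf$ is bounded on $[t_2,\infty)$ for every $k$. Theorem \ref{smooth} gives assertion (1).

All moments are now bounded for $t\ge T_*$, and $\mathcal D([2i,2i+2])\to0$ as $i\to\infty$. By Lemma \ref{relax},
\[
\int_{2i}^{2i+2}\|f-M\|_{L^1}dt\to0 .
\]
Interpolation with the uniform bounds gives convergence in all the stated norms.

If $\gamma\ge0$, we regard $f$ as a solution on $\TT^3$ and apply Theorem \ref{lin} from a large time on. This gives exponential decay in $L^2$, and by interpolation in every stated norm. \qed

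\section{Appendix}

We state the results quoted above, in the form in which we use them.

\begin{thm}[Velocity averaging; see \cite{PS}]\label{avg}
Let $g_n$ be bounded in $L^\infty$. Suppose that $\cT g_n=\sum_{|\alpha|\le2}\pa_v^\alpha h_n^\alpha$, with each $h_n^\alpha$ bounded in $L^1_{loc}$. Then for every $\varphi\in C_c^\infty(\R^3)$, the sequence $\int g_n\varphi\,dv$ is relatively compact in $L^1_{loc}$.
\end{thm}

This is the case of \cite{PS} obtained from the compact embedding of $L^1_{loc}$ in $W^{-1,p}_{loc}$, for $p>1$ close to $1$.

\begin{thm}[Rigidity; see \cite{De}]\label{rig}
Let $g\in L^1(I\times\TT\times\R^3)$ solve $\cT g=0$ on a time interval $I$. If $g(t,x,\cdot)$ is a Maxwellian or zero for almost every $(t,x)$, then $g$ does not depend on $(t,x)$.
\end{thm}

\begin{thm}[Smoothing; see \cite{GIMV,HS,Sn}]\label{smooth}
Let $-2<\gamma\le1$. Let $f\ge0$ solve \eqref{L} in distributions for $t_1<t<t_2$, with $\na f\in L^2_{loc}$. Suppose that $|f-M|\le\eta_*\lr v^{-10}$, and that $L_k=\sup\lr v^kf$ is finite for every $k$. Then $f$ is smooth. For $t>t_1+\tau$, each $\lr v^k\pa^\alpha f$ is bounded in terms of $\tau$ and finitely many $L_j$.
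\end{thm}

In \cite{HS,Sn} the decay in $v$ is Gaussian, but it serves only to absorb powers of $\lr v$. We recall why. The hypothesis makes $A[f]$ comparable to $A[M]$. Near a velocity $v_0$, a linear change of variables and a kinetic dilation by a negative power of $\lr{v_0}$ make the equation uniformly elliptic, with bounded lower-order coefficients \cite{CSS}. The estimate of \cite{GIMV} then bounds a fixed H\"older norm of $f$ by a power of $\lr{v_0}$ times the local supremum of $f$. The coefficients inherit this regularity, with polynomial growth. The Schauder estimates of \cite{HS} are then iterated, and each round costs a fixed power of $\lr{v_0}$.

\begin{thm}[Exponential stability; see \cite{CTW}]\label{lin}
Let $0\le\gamma\le1$ and let $k$ be large. Suppose that a datum on $\TT^3\times\R^3$ has the mass, momentum and energy of $M$, and is sufficiently close to $M$ in $H^3_xL^2_v(\lr v^k)$. Then the Landau equation has a unique global solution near $M$ in that space, and it converges to $M$ exponentially in $L^2$.
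\end{thm}

\begin{thebibliography}{99}
\bibitem{AV} R. Alexandre and C. Villani, On the Landau approximation in plasma physics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
\bibitem{AMSY} R. Alonso, Y. Morimoto, W. Sun and T. Yang, De Giorgi argument for weighted $L^2\cap L^\infty$ solutions to the non-cutoff Boltzmann equation, J. Stat. Phys. 190 (2023).
\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BCP} A. Biryuk, W. Craig and V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, C. R. Math. Acad. Sci. Paris 342 (2006).
\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987).
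\bibitem{Bou} F. Bouchut, Hypoelliptic regularity in kinetic equations, J. Math. Pures Appl. 81 (2002).
\bibitem{CSS} S. Cameron, L. Silvestre and S. Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{CTW} K. Carrapatoso, I. Tristani and K.-C. Wu, Cauchy problem and exponential stability for the inhomogeneous Landau equation, Arch. Ration. Mech. Anal. 221 (2016); erratum, 223 (2017).
\bibitem{Ce} C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation, Appl. Math. Lett. 5 (1992).
\bibitem{Deg} P. Degond, Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).
\bibitem{De} L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, Arch. Ration. Mech. Anal. 110 (1990).
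\bibitem{DHJ} L. Desvillettes, L.-B. He and J.-C. Jiang, A new monotonicity formula for the spatially homogeneous Landau equation with Coulomb potential and its applications, J. Eur. Math. Soc. 26 (2024).
\bibitem{DV0} L. Desvillettes and C. Villani, On the spatially homogeneous Landau equation for hard potentials, Part II, Comm. Partial Differential Equations 25 (2000).
\bibitem{DV} L. Desvillettes and C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005).
\bibitem{GH} W. Golding and C. Henderson, Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation, arXiv:2608.31071.
\bibitem{GGIV} F. Golse, M. P. Gualdani, C. Imbert and A. Vasseur, Partial regularity in time for the space-homogeneous Landau equation with Coulomb potential, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).
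\bibitem{GS} N. Guillen and L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025).
\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
\bibitem{HJ} L.-B. He and J.-C. Jiang, On the global dynamics of the inhomogeneous Boltzmann equation without angular cutoff: Hard potentials and Maxwellian molecules, arXiv preprint (2017).
\bibitem{HS} C. Henderson and S. Snelson, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, Arch. Ration. Mech. Anal. 236 (2020).
\bibitem{IS} C. Imbert and L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, J. Amer. Math. Soc. 35 (2022).
\bibitem{JSW} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.
\bibitem{Li} P.-L. Lions, On Boltzmann and Landau equations, Philos. Trans. Roy. Soc. London Ser. A 346 (1994).
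\bibitem{PS} B. Perthame and P. E. Souganidis, A limiting case for velocity averaging, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).
\bibitem{Sn} S. Snelson, Gaussian bounds for the inhomogeneous Landau equation with hard potentials, SIAM J. Math. Anal. 52 (2020).
\bibitem{Vi} C. Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, Adv. Differential Equations 1 (1996).
\bibitem{Wy} D. Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv:2305.07626.
\bibitem{Zhu} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
\end{thebibliography}

\end{document}
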